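\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\co}{\mathsf{c}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\p}{\partial}
\newcommand{\ux}{\underline{x}}
\newcommand{\tm}{\tilde\mu_N}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\indic}{\mathbf{1}}
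\DeclareMathOperator{\dv}{div}

\title[Hydrodynamic limits at the critical Riesz exponent]{Hydrodynamic limits of Newtonian particles with critical Riesz-type interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the compressible Euler equations with pressure $\rho^2/2$ from Newton's equations, in every dimension $d$, for particles at fixed density interacting through a fixed pair potential. The model interaction is $|x|^{-d}$. More generally, the potential has a repulsive core and a tail of size $O(|x|^{-d})$ whose integral diverges to $+\infty$, however slowly. We add no noise and make no ergodic hypothesis. Convergence holds, with a rate, for as long as the Euler solution is regular, and local Gibbs states of any fixed temperature are admissible initial data. We also obtain the incompressible Euler equations at low Mach number, both limits for many-body Schr\"odinger dynamics, and the porous medium equation for the gradient flow. The proof carries the renormalized commutator method of Nguyen, Rosenzweig and Serfaty to an exponent at which there is no mean field.
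\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main goal and method}
The subject of this article is the large-scale behavior of Newton's equations
\begin{equation}\label{micro}
\ddot q_i=-\sum_{j\neq i}\nabla V(q_i-q_j),\qquad i\in\{1,\dots,N\},
\end{equation}
for $N$ particles filling a region of volume of order $N$ in dimension $d\geq1$. The pair potential $V$ does not depend on $N$. Our model is the Riesz potential $|x|^{-s}$ at the \emph{critical} exponent $s=d$, which is the first exponent of the hypersingular range $s\geq d$. The actual assumptions, given in the next subsection, require neither homogeneity, nor radial symmetry, nor a sign outside the core.

To pass to macroscopic variables, set $\ep\coloneqq N^{-1/d}$, choose a unit of speed $U>0$, and let $x_i^t\coloneqq\ep q_i(t/(\ep U))$. Then \eqref{micro} becomes
\begin{equation}\label{sys}
\dot x_i=v_i,\qquad U^2\dot v_i=-N\nabla_{x_i}E_N,\qquad E_N(\ux_N)\coloneqq\frac1{2N^2}\sum_{i\neq j}\V_N(x_i-x_j),
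\end{equation}
where $\ux_N=(x_1,\dots,x_N)\in\Lambda^N$ and $\Lambda$ is $\R^d$ or $\T^d=(\R/\Z)^d$. On $\R^d$, the kernel $\V_N$ is $V_\ep\coloneqq\ep^{-d}V(\cdot/\ep)$. On $\T^d$ it is
\[
\V_N(x)\coloneqq V_\ep(x)+\sum_{k\in\Z^d\setminus\{0\}}\big(V_\ep(x+k)-V_\ep(k)\big),
\]
which means that the forces are summed over periodic images. Note that $E_N$ is the potential energy per particle in the units of \eqref{micro}.

Proving a hydrodynamic limit means showing that the empirical measure $\mu_N\coloneqq\frac1N\sum_i\delta_{x_i}$ and the velocities are described, as $N\to\infty$, by the equations of a fluid. We show that, when $U$ is the speed of sound, these are the compressible Euler equations with pressure $\rho^2/2$,
\begin{equation}\label{euler}
\p_t\rho+\dv(\rho u)=0,\qquad \p_tu+u\cdot\nabla u+\nabla\rho=0.
\end{equation}

The direct derivation of compressible Euler equations from \eqref{micro} is a problem going back to Morrey \cite{Mor55}; see \cite{PS26} for a recent discussion. The obstacle is that the microscopic stress must be replaced by a function of the conserved quantities, a step usually tied to ergodicity. Olla, Varadhan and Yau \cite{OVY93} achieve it by adding noise. For fermions, Nachtergaele and Yau \cite{NY03} assume an ergodic property. Unconditional results concern other situations: integrable models such as hard rods \cite{BDS83}, gases of vanishing volume fraction, through the Boltzmann equation \cite{DHM25}, and crystals, whose limit is elastodynamics \cite{OT13}.

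The closest earlier result is due to Oelschl\"ager \cite{Oel91}, who obtained \eqref{euler} by an energy method for \emph{moderate} interactions. There the potential is a regular, positive definite kernel, rescaled with $N$ so that its range contains a growing number of particles. The same scaling underlies derivations of the porous medium equation, from \cite{Oel90} to \cite{PME26}, and of \eqref{euler} from bosonic dynamics \cite{CSWZ24}.

For Riesz potentials with $s<d$, the limit is of mean-field type and can be studied by the modulated-energy method \cite{Ser20,NRS22}; see the survey \cite{Ros26}. Newtonian dynamics then lead to pressureless equations with a nonlocal force (Duerinckx and Serfaty, in the appendix of \cite{Ser20}) or, in supercritical scalings, to incompressible equations \cite{HI21,Ros23,RS25}. For $s\geq d$, the dynamical results we know of are one-dimensional \cite{HSST21,MS26}. In particular, McSwiggen and Serfaty \cite{MS26} recently derived porous medium equations from hypersingular Riesz gradient flows on the line. They use the ordering of the particles and the knowledge of one-dimensional minimizers. To our knowledge, no hydrodynamic limit was known for $|x|^{-d}$ in any dimension $d\geq2$, for either Newtonian or gradient dynamics.

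Our starting point is the idea of Nguyen, Rosenzweig and Serfaty \cite{NRS22}. They regard the variation of the modulated energy along a vector field as a commutator, estimate it for regular densities with no appeal to a stress-energy tensor, and reach point masses by smearing, with the close pairs paid for by the energy. At $s=d$ their modulated energy is undefined, because $|x|^{-d}$ is not locally integrable. Moreover, the optimal additive error $N^{s/d-1}$ in such estimates \cite{RS26,HRS25} no longer tends to zero. However, the energy per particle now diverges, at a rate $L_N$ which is of order $\log N$ in the model case. So an error of order one is enough.

For a function $h$ whose positive part $\rho=h_+$ is a probability density, we use the modulated energy
\begin{equation}\label{defF}
F_N(\ux_N,h)\coloneqq E_N(\ux_N)-L_N\int h\,d\mu_N+\frac{L_N}2\int\rho^2 .
\end{equation}
One may take $h=\rho$ on a first reading; negative values of $h$ serve to treat free boundaries. The stress tested against a vector field $\psi$ is
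\begin{equation}\label{defA}
A_N[\psi]\coloneqq\sum_i\psi(x_i)\cdot\nabla_{x_i}E_N=\frac1{2N^2}\sum_{i\ne j}(\psi(x_i)-\psi(x_j))\cdot\nabla\V_N(x_i-x_j).
\end{equation}
We prove that, for \emph{every} configuration,
\begin{equation}\label{fi}
\Big|A_N[\psi]+L_N\int\rho\dv\psi\,d\big(\mu_N-\tfrac12\rho\big)\Big|\leq C\|\nabla\psi\|_{C^\al}\big(F_N(\ux_N,h)+C_*\big),
\end{equation}
with constants independent of $N$. This inequality identifies the stress with an isotropic pressure, and it takes the place of ergodicity.

Two facts give \eqref{fi}. First, at the critical exponent the commutator equals $-\dv\psi$ times the interaction itself, up to an operator which is bounded on $L^2$ uniformly in $N$. Second, a non-integrable core controls an \emph{arbitrarily large} multiple of the squared $L^2$ norm of the smeared empirical measure. The core therefore absorbs the shear stress, the smearing errors, and the failure of positive definiteness.

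\subsection{Assumptions and statement of main results}
We call an even potential $V\in C^2(\R^d\setminus\{0\})$ \emph{admissible} if there are $r_0\in(0,1]$ and $C_0\geq1$ such that
\begin{gather}
V(x)\geq C_0^{-1}|x|^{-d}\quad\text{and}\quad|x||\nabla V(x)|\leq C_0V(x)\qquad\text{for }0<|x|\leq r_0,\label{ass1}\\
|\nabla^kV(x)|\leq C_0|x|^{-d-k}\qquad\text{for }|x|\geq r_0/2,\ k\in\{0,1,2\},\label{ass2}\\
L(R)\coloneqq\int_{r_0\leq|x|\leq R}V(x)\,dx\geq-C_0\qquad\text{for }R\geq r_0.\label{ass3}
\end{gather}
We set $L_N\coloneqq L(N^{1/d})$ and assume throughout that $V$ is admissible, $N\geq8^d$ and $L_N\geq1$. By \eqref{ass2}, $L_N\leq C\log N$. Our estimates become limit theorems when $L_N\to\infty$.

The kernel $\V_N$ is bounded below and tends to $+\infty$ at the origin. By conservation of energy, \eqref{sys} therefore has a unique global solution for any data with distinct positions. The same holds for the gradient flow \eqref{gf} below, along which $E_N$ decreases.

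Fix $\al\in(0,1)$ and $\sigma>\frac d2+2$. We say that $(h,u)\in C^1([0,T]\times\Lambda)$ is a \emph{regular pair} if $\rho^t\coloneqq h^t_+$ is a probability density for each $t$, if $\|\rho^t\|_{C^\al}$ and $\|\nabla u^t\|_{C^\al}$ are bounded on $[0,T]$, and if for some $B\geq0$,
\begin{equation}\label{R1}
R_1\coloneqq\p_th+u\cdot\nabla h+\rho\dv u\quad\text{satisfies}\quad|R_1|\leq Bh_- .
\end{equation}
It is a \emph{regular solution} of \eqref{euler} if, in addition,
\begin{equation}\label{R2}
R_2\coloneqq\p_tu+u\cdot\nabla u+\nabla h\quad\text{satisfies}\quad|R_2|\leq B\sqrt{h_-}.
\end{equation}
When $h\geq0$, these two conditions are just \eqref{euler}, and $B=0$. The total modulated energy is
\begin{equation}\label{defH}
\Hc_N(t)\coloneqq\frac{U^2}{2N}\sum_i|w_i^t|^2+F_N(\ux_N^t,h^t),\qquad w_i^t\coloneqq v_i^t-u^t(x_i^t).
\end{equation}

\begin{theorem}\label{thm:main}
Let $U^2=L_N$ and let $(h,u)$ be a regular solution of \eqref{euler} on $[0,T]$. There are constants $C,C_*$, depending only on $d,\al,\sigma,r_0,C_0$ and $\sup_t\|\rho^t\|_{C^\al}$, such that every solution of \eqref{sys} satisfies, for $t\in[0,T]$,
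\begin{gather}
\Hc_N(t)+C_*\leq\big(\Hc_N(0)+C_*\big)\exp\Big(C\int_0^t\big(\|\nabla u^\tau\|_{C^\al}+B\big)d\tau\Big),\label{main1}\\
\frac1N\sum_i|v_i^t-u^t(x_i^t)|^2+\|\mu_N^t-\rho^t\|_{H^{-\sigma}}^2\leq\frac{C}{L_N}\big(\Hc_N(t)+C_*\big).\label{main2}
\end{gather}
In particular, if $L_N\to\infty$ and $\Hc_N(0)=o(L_N)$, then for all $t\in[0,T]$,
\[
\frac1N\sum_i\delta_{(x_i^t,v_i^t)}\rightharpoonup\rho^t(x)\,dx\,\delta_{u^t(x)}(dv).
\]
\end{theorem}

\begin{remark}[Initial data]\label{rem:gibbs}
On $\T^d$, the probability measure proportional to $e^{-\beta N\Hc_N(0)}$ is the local Gibbs state of \eqref{micro} with inverse temperature $\beta$, mean velocity $Uu^0(\ep q)$ and chemical potential $L_Nh^0(\ep q)$. Proposition~\ref{prop:data} shows that it satisfies $\E\,\Hc_N(0)\leq C(1+\beta^{-1})$. The convergence thus holds in probability for any fixed temperature, and even for $\beta^{-1}=o(L_N)$. At fixed $\beta$, \eqref{main1} says more: the thermal energy per particle stays bounded on the Euler time scale.
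\end{remark}

In a weak norm the rate improves from $L_N^{-1/2}$ to $L_N^{-1}$, which is optimal in this generality (Remark~\ref{rem:sharp}).

\begin{corollary}\label{cor:rate}
In Theorem~\ref{thm:main}, let $\Lambda=\T^d$ and let $(\rho,u)$ be smooth with $\rho>0$. Set $D_N(t)\coloneqq\|\mu_N^t-\rho^t\|_{H^{-\sigma}}+\|\frac1N\sum_iw_i^t\delta_{x_i^t}\|_{H^{-\sigma}}$. Then, with $C$ depending also on $\rho,u,T$,
\[
\sup_{t\leq T}D_N(t)\leq CD_N(0)+CL_N^{-1}\big(\Hc_N(0)+C_*\big).
\]
\end{corollary}

Flows much slower than sound are incompressible.

\begin{theorem}\label{thm:inc}
Let $\Lambda=\T^d$, $U>0$, $h\equiv1$, and let $(u,P)$ be a smooth solution on $[0,T]$ of
\[
\p_tu+u\cdot\nabla u+\nabla P=0,\qquad\dv u=0 .
\]
Then every solution of \eqref{sys} satisfies, for $t\in[0,T]$ and with $C$ independent of $N$ and $U$,
\begin{equation}\label{inc}
\frac1N\sum_i|v_i^t-u^t(x_i^t)|^2+\frac{L_N}{U^2}\|\mu_N^t-1\|^2_{H^{-\sigma}}\leq C\Big(\frac{\Hc_N(0)+C_*}{U^2}+\frac{U^2}{L_N}\Big).
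\end{equation}
The right-hand side tends to zero if $1\ll U^2\ll L_N$ and $\Hc_N(0)=o(U^2)$.
\end{theorem}

The last statement concerns the gradient flow and the porous medium equation,
\begin{equation}\label{gf}
L_N\dot x_i=-N\nabla_{x_i}E_N,\qquad\qquad\p_t\rho=\tfrac12\Delta\rho^2 .
\end{equation}
We call $h$ a regular solution of the latter if $(h,-\nabla h)$ is a regular pair.

\begin{theorem}\label{thm:pme}
Let $h$ be a regular solution of the porous medium equation on $[0,T]$. With constants as in Theorem~\ref{thm:main}, every solution of the gradient flow satisfies
\begin{multline*}
C^{-1}L_N\|\mu_N^t-\rho^t\|^2_{H^{-\sigma}}\leq F_N(\ux_N^t,h^t)+C_*\\
\leq\big(F_N(\ux_N^0,h^0)+C_*\big)\exp\Big(C\int_0^t\big(\|\nabla^2h^\tau\|_{C^\al}+B\big)d\tau\Big).
\end{multline*}
\end{theorem}

\begin{remark}[Regular solutions]
On $\T^d$, the classical local solutions of \eqref{euler} with $H^k$ data, $k>\frac d2+1+\al$, and $\rho^0>0$ are regular. Smooth positive solutions of the porous medium equation on $\T^d$ are global and converge exponentially to $1$ with all derivatives, so for them Theorem~\ref{thm:pme} is uniform in time.

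The definition also covers a bounded cloud of gas with a physical vacuum boundary, as in \cite{CS12}. Suppose that $\rho$ and $u$ are $C^2$ up to a $C^2$ free boundary on which $\nabla\rho\neq0$. Extend them to functions $h,u$ bounded in $C^2$, with $h\leq-c\min\{1,\operatorname{dist}(\cdot,\operatorname{supp}\rho^t)\}$ outside the gas. Then $R_1$ and $R_2$ are bounded, Lipschitz and zero in the gas, so \eqref{R1} and \eqref{R2} hold. Likewise, the Barenblatt solution is regular for positive times, with $h$ a quadratic polynomial.
\end{remark}

\subsection{Examples of potentials and scope of the results}
The potential $|x|^{-d}$ is admissible, with $L_N$ of order $\log N$. So is, in dimension three, a Lennard-Jones potential with an arbitrarily weak critical tail and an arbitrary dipolar term,
\[
V(x)=|x|^{-12}-|x|^{-6}+a|x|^{-3}+b\,(|x|^2-3x_3^2)|x|^{-5},\qquad a>0,\ b\in\R .
\]
Tails such as $|x|^{-d}(\log|x|\,\log\log|x|)^{-1}$ are also allowed, so the limit theorems extend all the way to the threshold of integrability.

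The constants depend on $V$ only through $r_0$ and $C_0$. The estimates thus apply uniformly to smooth truncations of $|x|^{-d}$ at a distance $R$. For these finite-range potentials they give \eqref{euler} up to an error $O(1/\log R)$ in \eqref{main2}, uniformly in $N\geq R^d$, whenever $\Hc_N(0)=O(1)$.

We do not obtain an exact limit for a fixed integrable tail. In that case the thermal pressure is as large as the interaction pressure, and Morrey's problem remains open. In our regime the interaction pressure dominates, which is why no temperature appears in \eqref{euler}. We also say nothing about times after the formation of shocks.

\subsection{Organization of the article}
Section~\ref{sec:ME} establishes the coercivity of $F_N$. Section~\ref{sec:comm} contains the commutator estimate for $L^2$ densities, and Section~\ref{sec:ren} its renormalization \eqref{fi}. The results above are proved in Section~\ref{sec:gron}. Section~\ref{sec:data} constructs initial data, and Section~\ref{sec:quantum} treats quantum dynamics.

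\subsection{Notation}
We write $h=h_+-h_-$ with $h_\pm=\max\{\pm h,0\}$, and $\hat k(\xi)=\int e^{-ix\cdot\xi}k(x)dx$. The norm of $C^\al$ includes the supremum norm. On $\T^d$, $x-y$ stands for a shortest representative, and kernels supported in $\overline{B(0,\frac14)}$ are viewed as periodic functions; their Fourier coefficients are then the values of $\hat k$ on $2\pi\Z^d$. Unless otherwise stated, $C$ and $O(\cdot)$ depend only on $d,\al,\sigma,r_0,C_0$ and an upper bound for $\|\rho\|_{C^\al}$.

\section{The modulated energy}\label{sec:ME}
In Sections~\ref{sec:ME}--\ref{sec:ren}, we fix a configuration $\ux_N$ of distinct points and a continuous function $h$ such that $\rho=h_+\in C^\al$ is a probability density.

\subsection{Splitting the potential}
Let $\chi\in C_c^\infty(B(0,1))$ be radial, with $0\leq\chi\leq1$ and $\chi=1$ on $B(0,\frac12)$. We separate the microscopic, intermediate and macroscopic distances by setting
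\[
\co\coloneqq\chi\Big(\frac{\cdot}{r_0\ep}\Big)V_\ep,\qquad\g\coloneqq\Big(\chi(4\,\cdot)-\chi\Big(\frac\cdot{r_0\ep}\Big)\Big)V_\ep,\qquad\bb\coloneqq\V_N-\co-\g .
\]
All three kernels are even. Errors will be measured by $\omega(x)\coloneqq\ep(\ep+|x|)^{-d-1}$, which satisfies $\int\omega\leq C$.

By \eqref{ass2} and scaling, $|\nabla^kV_\ep(x)|\leq C_0|x|^{-d-k}$ for $|x|\geq r_0\ep/2$. In particular, the terms of the series defining $\V_N$ on $\T^d$ and their gradients are $O(|k|^{-d-1})$. Together with \eqref{ass1}, this gives
\begin{gather}
\co(x)\geq C_0^{-1}|x|^{-d}\indic_{|x|\leq r_0\ep/2},\qquad|x||\nabla\co|\leq C(\co+\omega),\qquad|\bb|+|x||\nabla\bb|\leq C,\label{cb}\\
\operatorname{supp}\g\subset\{r_0\ep/2\leq|x|\leq\tfrac14\},\qquad|\nabla^k\g(x)|\leq C(\ep+|x|)^{-d-k}\quad(k\leq2).\label{gb}
\end{gather}
The integral $\int_{|x|\leq r}\g$ is $O(1)$ for $r\leq r_0\ep$. It equals $L(r/\ep)+O(1)$ for $r_0\ep\leq r\leq\frac18$, and $L_N+O(1)$ for $r\geq\frac18$. By \eqref{ass3}, therefore,
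\begin{equation}\label{gint}
\int\g=L_N+O(1),\qquad\int_{|x|\leq r}\g\geq-C\quad\text{for all }r>0.
\end{equation}
We will also need the kernels
\[
\kk_{ab}\coloneqq\p_b(x_a\g)=x_a\p_b\g+\delta_{ab}\g,\qquad1\leq a,b\leq d .
\]

\begin{lemma}\label{lem:four}
We have $\hat\g\geq-C$ and $|\hat\kk_{ab}|\leq C$ on $\R^d$. Moreover,
\begin{equation}\label{local}
\|\g*\rho-L_N\rho\|_{L^\infty}+\|\kk_{ab}*\rho\|_{L^\infty}\leq C .
\end{equation}
\end{lemma}
\begin{proof}
Let $k$ be $\g$ or $\kk_{ab}$. By \eqref{gb}, $|k|\leq C|x|^{-d}$ and $|\nabla k|\leq C|x|^{-d-1}$. For $\xi\neq0$ put $r=|\xi|^{-1}$. We use $|e^{-ix\cdot\xi}-1|\leq|x|/r$ inside $B(0,r)$ and integrate by parts once outside, obtaining
\[
\Big|\hat k(\xi)-\int_{|x|\leq r}k\Big|\leq\frac1r\int_{|x|\leq r}|x||k|+r\int_{|x|>r}|\nabla k|+r\int_{|x|=r}|k|\leq C .
\]
For $\g$ we conclude by \eqref{gint}. For $\kk_{ab}$, the divergence theorem gives $|\int_{|x|\leq r}\kk_{ab}|\leq r\int_{|x|=r}|\g|\leq C$. The case $\xi=0$ follows by continuity. Finally,
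\[
\Big|k*\rho(x)-\rho(x)\int k\Big|\leq C\int_{|z|\leq1/4}|z|^{\al-d}dz\leq C,
\]
which gives \eqref{local} by \eqref{gint} and $\int\kk_{ab}=0$.
\end{proof}

Fix a constant $C_1\geq1$ with $\hat\g+C_1\geq1$. For real $f\in L^2(\Lambda)$, define
\begin{equation}\label{norm}
\|f\|_\g^2\coloneqq\iint\g(x-y)f(x)f(y)\,dxdy+C_1\|f\|_{L^2}^2\geq\|f\|_{L^2}^2 .
\end{equation}

\subsection{Smearing}
Partition $\Lambda$ into half-open cubes $Q$ of side $\ell\coloneqq1/\lceil1/\ep\rceil\in[\ep/2,\ep]$. Let $Q(i)$ be the cube containing $x_i$, and $n_Q$ the number of particles in $Q$. We spread each particle over its cube and set
\[
\tm\coloneqq\frac1N\sum_i\ell^{-d}\indic_{Q(i)},\qquad f_N\coloneqq\tm-\rho,\qquad M_N\coloneqq\frac1N\sum_Qn_Q^2\geq1 .
\]
Since $N\ell^d\geq2^{-d}$,
\begin{equation}\label{L2}
\|\tm\|_{L^2}^2+\|f_N\|_{L^2}^2\leq CM_N .
\end{equation}
Since $L_N\ep^\al\leq C$, every $\phi\in C^\al$ satisfies
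\begin{equation}\label{lin}
L_N\Big|\int\phi\,d(\mu_N-\tm)\Big|\leq C\|\phi\|_{C^\al}.
\end{equation}

\begin{lemma}\label{lem:smear}
We have $\iint\omega(x-y)\,d\mu_N^{\otimes2}\leq CM_N$. If $K\in C^1(\Lambda^2)$ satisfies $|\nabla K(x,y)|\leq(\ep+|x-y|)^{-d-1}$, then
\[
\Big|\iint K\,d\mu_N^{\otimes2}-\iint K\,d\tm^{\otimes2}\Big|\leq CM_N .
\]
\end{lemma}
\begin{proof}
The values of $\ep+|x-y|$ on $Q(i)\times Q(j)$ are comparable, with a constant depending only on $d$. Hence, for $(x,y)$ in this set,
\[
\omega(x_i-x_j)+|K(x_i,x_j)-K(x,y)|\leq C\omega(x-y).
\]
Average over $Q(i)\times Q(j)$ and over all $i,j$. By Young's inequality and \eqref{L2}, $\iint\omega(x-y)\,d\tm^{\otimes2}\leq\|\omega\|_{L^1}\|\tm\|_{L^2}^2\leq CM_N$.
\end{proof}

\subsection{Control of microscale interactions}
Let $I_N\coloneqq\frac1{2N^2}\sum_{i\neq j}\co(x_i-x_j)\geq0$ be the core energy. The next lemma plays the role of \cite[Corollary 2.3]{NRS22}. It is a form of the classical superstability of non-integrable cores (cf.\ \cite{Rue70}). What matters is that $A$ is arbitrary.

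\begin{lemma}\label{lem:core}
For every $A>0$ there is $C_A$, depending only on $A,d,r_0,C_0$, such that $AM_N\leq I_N+C_A$.
\end{lemma}
\begin{proof}
Divide each cube into $2^{md}$ equal subcubes. By Cauchy--Schwarz, the squares of their occupation numbers sum to at least $2^{-md}NM_N$. Thus
\[
\#\{(i,j):i\neq j,\ |x_i-x_j|\leq\sqrt d\,2^{-m}\ep\}\geq2^{-md}NM_N-N .
\]
Choose $m_0$ with $\sqrt d\,2^{-m_0}\leq r_0/2$. Summing a geometric series and using \eqref{cb},
\[
\sum_{m\geq m_0}2^{md}\indic_{|x|\leq\sqrt d\,2^{-m}\ep}\leq C\ep^d|x|^{-d}\indic_{|x|\leq r_0\ep/2}\leq CN^{-1}\co(x).
\]
Keep the first $J$ terms, take $x=x_i-x_j$, sum over $i\neq j$ and divide by $N$. This gives $JM_N\leq CI_N+2^{(m_0+J)d}$, with $C$ independent of $J$. Now choose $J\geq CA$.
\end{proof}

\subsection{Coerciveness}
\begin{proposition}\label{prop:coer}
We have
\begin{equation}\label{expand}
F_N(\ux_N,h)=I_N+\frac12\|f_N\|_\g^2+L_N\int h_-\,d\mu_N+O(M_N).
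\end{equation}
Moreover, there is a constant $C_*$ such that
\begin{gather}
\frac12I_N+M_N+\frac12\|f_N\|_\g^2+L_N\int h_-\,d\mu_N\leq F_N(\ux_N,h)+C_*,\label{coer}\\
L_N\|\mu_N-\rho\|_{H^{-\sigma}}^2\leq C\big(F_N(\ux_N,h)+C_*\big).\label{sob}
\end{gather}
\end{proposition}
\begin{proof}
The contribution of $\bb$ to $E_N$ is $O(1)$. In the contribution of $\g$ we may include the terms $i=j$, as $\g(0)=0$. By \eqref{gb} and Lemma~\ref{lem:smear},
\begin{align*}
E_N&=I_N+\frac12\iint\g(x-y)\,d\tm^{\otimes2}+O(M_N)\\
&=I_N+\frac12\iint\g(x-y)f_N(x)f_N(y)\,dxdy+\int(\g*\rho)\big(\tm-\tfrac12\rho\big)+O(M_N).
\end{align*}
By \eqref{local} and \eqref{lin}, the last integral is $L_N\int\rho\,d\mu_N-\frac12L_N\int\rho^2+O(1)$. Since $\rho-h=h_-$, we obtain \eqref{expand} from \eqref{defF}, \eqref{norm} and \eqref{L2}.

Let $C'$ be the implicit constant in \eqref{expand}. Lemma~\ref{lem:core} provides $C_*$ with $(C'+1)M_N\leq\frac12I_N+C_*$, which proves \eqref{coer}.

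Since $\int|x||\g|\leq C$, we have $|\hat\g(\xi)-\hat\g(0)|\leq C|\xi|$. With \eqref{gint}, this yields
\[
L_N\leq\hat\g(\xi)+C(1+|\xi|)\leq C(1+|\xi|)(\hat\g(\xi)+C_1).
\]
Thus $L_N\|f_N\|^2_{H^{-1/2}}\leq C\|f_N\|_\g^2$. Functions in $H^\sigma$ are Lipschitz, so $\|\mu_N-\tm\|_{H^{-\sigma}}\leq C\ep$. As $L_N\ep^2\leq C\leq CM_N$, \eqref{sob} follows from \eqref{coer}.
\end{proof}

\section{The commutator estimate}\label{sec:comm}
For a vector field $\psi$ on $\Lambda$, define the symmetric kernel
\[
\K_\psi(x,y)\coloneqq(\psi(x)-\psi(y))\cdot\nabla\g(x-y).
\]
The following is the critical counterpart of \cite[Proposition 3.1]{NRS22}. The homogeneous Sobolev norm used there is replaced by $\|\cdot\|_\g$, which depends on $N$, while the constant does not.

\begin{proposition}\label{prop:comm}
For every real $f\in L^2(\Lambda)$,
\[
\Big|\iint\K_\psi(x,y)f(x)f(y)\,dxdy\Big|\leq C\|\nabla\psi\|_{C^\al}\|f\|_\g^2 .
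\]
\end{proposition}
\begin{proof}
We may assume $\|\nabla\psi\|_{C^\al}=1$. By Taylor's formula at $x$, \eqref{gb}, and the identity $x_a\p_b\g=\kk_{ab}-\delta_{ab}\g$,
\begin{equation}\label{taylor}
\K_\psi(x,y)=-\dv\psi(x)\,\g(x-y)+\sum_{a,b}\p_a\psi_b(x)\,\kk_{ab}(x-y)+O\big(\eta(x-y)\big),
\end{equation}
where $\eta(z)\coloneqq|z|^{\al-d}\indic_{|z|\leq1/4}$ is integrable.

\medskip\noindent{\bf The bounded part.} The second term of \eqref{taylor} contributes at most $C\|f\|_{L^2}^2$, by Lemma~\ref{lem:four} and Plancherel's theorem. So does the third, by Young's inequality.

\medskip\noindent{\bf The pressure part.} We take a square root, as in the usual proof of G{\aa}rding's inequality. Since $|\dv\psi|\leq d$, the functions $\zeta_\pm\coloneqq(2d\pm\dv\psi)^{1/2}$ satisfy $\|\zeta_\pm\|_{C^\al}\leq C$. Therefore
\[
(2d\pm\dv\psi(x))\,\g(x-y)=\zeta_\pm(x)\zeta_\pm(y)\,\g(x-y)+O\big(\eta(x-y)\big).
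\]
Integrate against $f(x)f(y)$. Since $\hat\g\geq-C$, the right-hand side gives at least $-C\|\zeta_\pm f\|_{L^2}^2-C\|f\|_{L^2}^2\geq-C\|f\|_{L^2}^2$. Using both signs, we find
\begin{multline*}
\Big|\iint\dv\psi(x)\,\g(x-y)f(x)f(y)\,dxdy\Big|\\
\leq2d\iint\g(x-y)f(x)f(y)\,dxdy+C\|f\|_{L^2}^2 .
\end{multline*}
We conclude by \eqref{norm}.
\end{proof}

\section{Renormalization of the commutator estimate}\label{sec:ren}
We now return to point masses and prove \eqref{fi}. Set
\begin{equation}\label{defR}
\Rc_N[\psi]\coloneqq A_N[\psi]+L_N\int\rho\dv\psi\,d\mu_N-\frac{L_N}2\int\rho^2\dv\psi .
\end{equation}

\begin{proposition}\label{prop:ren}
We have $|\Rc_N[\psi]|\leq C\|\nabla\psi\|_{C^\al}\big(F_N(\ux_N,h)+C_*\big)$.
\end{proposition}
\begin{proof}
Assume again $\|\nabla\psi\|_{C^\al}=1$. The kernel $\K_\psi$ is symmetric and vanishes on the diagonal. Hence $A_N[\psi]$ is the sum of
\begin{align*}
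\mathrm{Term}_1&\coloneqq\frac12\iint\K_\psi(x,y)f_N(x)f_N(y)\,dxdy,\\
\mathrm{Term}_2&\coloneqq\int\Big(\int\K_\psi(x,y)\rho(y)\,dy\Big)\big(\tm-\tfrac12\rho\big)(x)\,dx,\\
\mathrm{Term}_3&\coloneqq\frac12\iint\K_\psi\,d\big(\mu_N^{\otimes2}-\tm^{\otimes2}\big),\\
\mathrm{Term}_4&\coloneqq\frac1{2N^2}\sum_{i\neq j}(\psi(x_i)-\psi(x_j))\cdot\nabla(\co+\bb)(x_i-x_j).
\end{align*}

\noindent{\bf Estimate for $\mathrm{Term}_1$.} Proposition~\ref{prop:comm} gives $|\mathrm{Term}_1|\leq C\|f_N\|_\g^2$.

\medskip\noindent{\bf Estimate for $\mathrm{Term}_2$.} By \eqref{taylor} and \eqref{local}, the inner integral is $-L_N\rho(x)\dv\psi(x)+O(1)$, uniformly in $x$. Applying \eqref{lin} to $\phi=\rho\dv\psi$, we get
\[
\mathrm{Term}_2=-L_N\int\rho\dv\psi\,d\mu_N+\frac{L_N}2\int\rho^2\dv\psi+O(1).
\]

\noindent{\bf Estimate for $\mathrm{Term}_3$.} By \eqref{gb},
\[
|\nabla\K_\psi(x,y)|\leq C|\nabla\g(x-y)|+C|x-y||\nabla^2\g(x-y)|\leq C(\ep+|x-y|)^{-d-1}.
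\]
Lemma~\ref{lem:smear} then gives $|\mathrm{Term}_3|\leq CM_N$.

\medskip\noindent{\bf Estimate for $\mathrm{Term}_4$.} By \eqref{cb}, each summand is bounded in absolute value by $C(\co+\omega+1)(x_i-x_j)$. The first assertion of Lemma~\ref{lem:smear} yields $|\mathrm{Term}_4|\leq C(I_N+M_N)$.

\medskip\noindent{\bf Conclusion.} Altogether, $|\Rc_N[\psi]|\leq C(\|f_N\|_\g^2+I_N+M_N)$, and \eqref{coer} finishes the proof.
\end{proof}

\section{Gronwall argument}\label{sec:gron}
We first record three identities. For any $C^1$ field $u$, any solution of \eqref{sys}, and $w_i=v_i-u(x_i)$, differentiation gives
\begin{equation}\label{id1}
\frac d{dt}\Big(\frac{U^2}{2N}\sum_i|w_i|^2+E_N\Big)=A_N[u]-\frac{U^2}N\sum_iw_i\cdot\big(\p_tu+u\cdot\nabla u+w_i\cdot\nabla u\big)(x_i).
\end{equation}
For any $C^1$ function $\phi$ and any motion with $\dot x_i=v_i$,
\begin{equation}\label{id2}
\frac d{dt}\int\phi\,d\mu_N=\int(\p_t\phi+u\cdot\nabla\phi)\,d\mu_N+\frac1N\sum_iw_i\cdot\nabla\phi(x_i).
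\end{equation}
For a regular pair, $\rho^2$ is $C^1$ and $\rho R_1=0$, so that $\p_t\rho^2+\dv(\rho^2u)=-\rho^2\dv u$. Hence $t\mapsto\int\rho^2$ is Lipschitz, and
\begin{equation}\label{id3}
\frac d{dt}\int\rho^2=-\int\rho^2\dv u .
\end{equation}
On $\R^d$ this is justified by testing with $\chi(\cdot/R)$ and letting $R\to\infty$, since $u$ grows at most linearly and $\rho^2$ is bounded in $L^1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine \eqref{id1} with $U^2=L_N$, \eqref{id2} with $\phi=h$, and \eqref{id3}. In the notation \eqref{R1}, \eqref{R2}, \eqref{defR}, the result is
\[
\frac{d\Hc_N}{dt}=\Rc_N[u]-\frac{L_N}N\sum_iw_i\cdot\big(w_i\cdot\nabla u+R_2\big)(x_i)-L_N\int R_1\,d\mu_N .
\]
We have $|w_i\cdot R_2|\leq\frac B2(|w_i|^2+h_-)$ and $|R_1|\leq Bh_-$. Proposition~\ref{prop:ren} and \eqref{coer} therefore give
\[
\frac{d\Hc_N}{dt}\leq C\big(\|\nabla u\|_{C^\al}+B\big)(\Hc_N+C_*),
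\]
and Gronwall's lemma proves \eqref{main1}. The bound \eqref{main2} follows from \eqref{sob}. If its right-hand side tends to zero, then $\mu_N^t\rightharpoonup\rho^t$ as probability measures and $\frac1N\sum_i|w_i^t|\to0$. Since $u^t$ is continuous, the last assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
Fix $t_1\leq T$ and smooth $(\phi,\psi)$ at time $t_1$, of norm at most one in $H^\sigma$. Solve backwards the linear system
\[
\p_t\phi+u\cdot\nabla\phi+\dv(\rho\psi)=0,\qquad\p_t\psi+u\cdot\nabla\psi-\sum_b\psi_b\nabla u_b+\nabla\phi=0 .
\]
It becomes symmetric hyperbolic when the second equation is multiplied by $\rho>0$. The solution is thus smooth, and bounded by $C$ in $H^\sigma\subset C^2$ on $[0,t_1]$. Let
\[
Y\coloneqq\int\phi\,d(\mu_N-\rho)+\frac1N\sum_i\psi(x_i)\cdot w_i .
\]
We have $\dot w_i=\dot v_i+(\nabla\rho-w_i\cdot\nabla u)(x_i)$. By \eqref{sys}, \eqref{defR}, and $\int\rho\dv(\rho\psi)=\frac12\int\rho^2\dv\psi$,
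\[
\frac1N\sum_i\psi(x_i)\cdot\big(\dot v_i+\nabla\rho(x_i)\big)=\int\dv(\rho\psi)\,d(\mu_N-\rho)-\frac{\Rc_N[\psi]}{L_N}.
\]
By the choice of $(\phi,\psi)$, all terms linear in $\mu_N-\rho$ or $w_i$ cancel in $dY/dt$, and we are left with
\[
\frac{dY}{dt}=\frac1N\sum_iw_i\cdot(w_i\cdot\nabla\psi)(x_i)-\frac{\Rc_N[\psi]}{L_N}.
\]
By Proposition~\ref{prop:ren} and \eqref{main1}, this is $O(L_N^{-1}(\Hc_N(0)+C_*))$. Since $|Y(0)|\leq CD_N(0)$, it remains to integrate and take the supremum over the data at time $t_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inc}]
In the spirit of \cite{HI21}, we use the pressure as a corrector. Normalize $P$ to have mean zero. Then $\p_tP+u\cdot\nabla P$ also has mean zero. If $\phi$ is either of these two functions, \eqref{sob} gives
\begin{equation}\label{corr}
U^2\Big|\int\phi\,d\mu_N\Big|\leq CU^2\Big(\frac{F_N+C_*}{L_N}\Big)^{1/2}\leq\frac12(F_N+C_*)+C_2\frac{U^4}{L_N}
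\end{equation}
for some $C_2\geq1$. Consequently,
\[
G\coloneqq\Hc_N+C_*+2C_2\frac{U^4}{L_N}-U^2\int P\,d\mu_N
\]
is comparable to $\Hc_N+C_*+U^4/L_N$. Since $F_N(\cdot,1)=E_N-\frac12L_N$, identities \eqref{id1} and \eqref{id2} yield
\[
\frac{dG}{dt}=A_N[u]-\frac{U^2}N\sum_iw_i\cdot(w_i\cdot\nabla u)(x_i)-U^2\int(\p_tP+u\cdot\nabla P)\,d\mu_N .
\]
As $\dv u=0$, we have $A_N[u]=\Rc_N[u]$. Proposition~\ref{prop:ren} and \eqref{corr} give $dG/dt\leq CG$, and so
\begin{equation}\label{incH}
\Hc_N(t)+C_*\leq C\big(\Hc_N(0)+C_*+U^4/L_N\big).
\end{equation}
Dividing by $U^2$ and using \eqref{sob}, we obtain \eqref{inc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pme}]
Let $u=-\nabla h$, $v_i=\dot x_i$ and $w_i=v_i-u(x_i)$. By \eqref{gf},
\[
\frac{dE_N}{dt}=A_N[u]+\sum_iw_i\cdot\nabla_{x_i}E_N=A_N[u]-\frac{L_N}N\sum_iw_i\cdot v_i .
\]
With \eqref{id2} and \eqref{id3}, this gives
\[
\frac{dF_N}{dt}=\Rc_N[u]-\frac{L_N}N\sum_i|w_i|^2-L_N\int R_1\,d\mu_N\leq C\big(\|\nabla^2h\|_{C^\al}+B\big)(F_N+C_*).
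\]
We conclude by Gronwall's lemma and \eqref{sob}.
\end{proof}

\section{Well-prepared data}\label{sec:data}
Independent samples of $\rho$ have infinite mean energy, because the core is not integrable. It suffices to rearrange them at the microscopic scale.

\begin{proposition}\label{prop:data}
Let $h$ be Lipschitz, with $\rho=h_+$ a probability density, and let $C$ depend also on $\|\nabla h\|_{L^\infty}$. There is a probability density on $\Lambda^N$, bounded by $C^N$, under which
\[
\E F_N(\ux_N,h)\leq C,\qquad\E\|\mu_N-\rho\|_{H^{-\sigma}}\leq C(\ep+N^{-1/2}).
\]
If $\Lambda=\T^d$, the Gibbs state of Remark~\ref{rem:gibbs} with $h^0=h$ satisfies $\E\,\Hc_N(0)\leq C(1+\beta^{-1})$.
\end{proposition}
\begin{proof}
\noindent{\bf Construction.} Draw $y_1,\dots,y_N$ independently with law $\rho$, and let $Q(i)$ be the cube containing $y_i$. Divide each occupied cube into $m_Q^d$ equal cells, where $m_Q\coloneqq\lceil n_Q^{1/d}\rceil$. Assign its $n_Q$ particles to distinct cells, uniformly at random. Then choose $x_i$ uniformly in the cube $S_i$ that has the same center as its cell and half the side.

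There are at least $n_Q!$ assignments in $Q$, and $m_Q^d\leq2^dn_Q$. The density of $\ux_N$ is therefore at most
\[
\big(\|\rho\|_{L^\infty}\ell^d\big)^N\prod_{Q:\,n_Q\geq1}\frac{(4^dn_Q\ell^{-d})^{n_Q}}{n_Q!}\leq\big(4^de\|\rho\|_{L^\infty}\big)^N .
\]
The bound in $H^{-\sigma}$ follows from $|x_i-y_i|\leq\sqrt d\,\ep$ and the independence of the $\delta_{y_i}$, which are bounded in this Hilbert space.

\medskip\noindent{\bf Energy.} We bound each term of \eqref{expand}. Integrating the second inequality of \eqref{ass1} along rays gives $V(x)\leq C|x|^{-C_0}$ for $|x|\leq r_0$. The distance from $x_i$ to any other particle is at least $\ell/(4m_{Q(i)})$. Hence
\[
\co(x_i-x_j)\leq CNn_{Q(i)}^{C_0/d}\,\indic_{|x_i-x_j|\leq\ep}.
\]
Each cube is within distance $\ep$ of boundedly many others. By Young's inequality, with $k\coloneqq3+\lceil C_0/d\rceil$,
\[
I_N+M_N\leq\frac CN\sum_Qn_Q^k .
\]
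The variable $n_Q$ is binomial with mean $N\int_Q\rho\leq\|\rho\|_{L^\infty}$. Thus $\E n_Q^k\leq CN\int_Q\rho$, and the right-hand side has bounded expectation.

Next, $\tm$ is an average of $N$ independent probability densities with common mean $\tilde\rho$, where $\tilde\rho$ is obtained by averaging $\rho$ on each cube. Therefore
\[
\E\iint\g(x-y)f_N(x)f_N(y)\,dxdy\leq\|\g\|_{L^1}\|\tilde\rho-\rho\|_{L^\infty}\|\tilde\rho-\rho\|_{L^1}+\frac2N\|\g\|_{L^\infty}\leq C,
\]
because $\|\g\|_{L^1}\leq C\log N$, $\|\tilde\rho-\rho\|_{L^\infty}\leq C\ep^\al$ and $\|\g\|_{L^\infty}\leq CN$. With \eqref{L2}, this gives $\E\|f_N\|_\g^2\leq C$. Finally, $h(y_i)>0$ almost surely, so $L_Nh_-\leq CL_N\ep\leq C$ on every occupied cube. This proves $\E F_N\leq C$.

\medskip\noindent{\bf Gibbs states.} The $w_i$ are independent Gaussians, and the kinetic part of $\Hc_N(0)$ has mean $d/(2\beta)$. The law of the positions minimizes $\beta N\int F_N\,\nu+\int\nu\log\nu$ over probability densities $\nu$ on $(\T^d)^N$. The density just constructed shows that the minimum is at most $CN(\beta+1)$. Since $\int\nu\log\nu\geq0$ on a space of volume one, the minimizer satisfies $\int F_N\,\nu\leq C(1+\beta^{-1})$.
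\end{proof}

\begin{remark}\label{rem:sharp}
The factor $L_N^{-1}$ in Corollary~\ref{cor:rate} cannot be replaced by $o(L_N^{-1})$. Take $V=|x|^{-d}$, a smooth nonconstant $\rho^0>0$, and $u^0=0$. By Proposition~\ref{prop:data} and $F_N\geq-C_*$, there are data at rest with $\Hc_N(0)\leq C$ and $D_N(0)\leq C(\ep+N^{-1/2})$. Apply the corollary to the same solution of \eqref{micro} with $r_0=1$ and with $r_0=\frac12$. The two values of $L_N$ differ by a constant $c>0$, so one microscopic time corresponds to the macroscopic times $t$ and $t'=t(1+c/L_N)^{1/2}$. A better rate would force $\|\rho^{t'}-\rho^t\|_{H^{-\sigma}}=o(L_N^{-1})$. This is false for small $t>0$, where $\p_t\rho^t\not\equiv0$.
\end{remark}

\section{Quantum dynamics}\label{sec:quantum}
Since \eqref{fi} holds for every configuration, it can be averaged against a wave function, as Golse and Paul \cite{GP22} did for Coulomb interactions. Let $\Lambda=\T^d$. The quantization of \eqref{micro} with Planck constant equal to one reads, in macroscopic variables,
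\begin{equation}\label{schr}
i\hbar\,\p_t\Psi=-\frac{\hbar^2}2\Delta\Psi+W\Psi,\qquad\hbar\coloneqq\frac\ep U,\qquad W\coloneqq\frac N{U^2}E_N .
\end{equation}
The Hamiltonian is defined by its closed, semibounded quadratic form on the dense domain $\mathcal Q\coloneqq\{\Psi\in H^1(\Lambda^N):\int I_N|\Psi|^2<\infty\}$. The flow preserves $\mathcal Q$ and the energy. We write $\langle\cdot\rangle$ for averages against $|\Psi|^2$ and set
\[
\bu(\ux_N)\coloneqq(u(x_1),\dots,u(x_N)),\quad\mathsf D\coloneqq-i\hbar\nabla-\bu,\quad\Hc_N^{\mathrm q}\coloneqq\frac{U^2}{2N}\|\mathsf D\Psi\|_{L^2}^2+\langle F_N(\cdot,h)\rangle .
\]

\begin{theorem}\label{thm:quantum}
Let $\Psi$ solve \eqref{schr} with normalized $\Psi^0\in\mathcal Q$, and let $u$ be smooth. In the setting of Theorem~\ref{thm:main},
\[
\Hc_N^{\mathrm q}(t)+C_*\leq C\big(\Hc_N^{\mathrm q}(0)+C_*\big)\qquad\text{for }t\in[0,T],
\]
with $C$ depending also on $h,u,T$. In the setting of Theorem~\ref{thm:inc}, $\Hc_N^{\mathrm q}$ satisfies \eqref{incH}. In both cases,
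\[
\frac{U^2}N\|\mathsf D\Psi\|^2_{L^2}+L_N\big\langle\|\mu_N-\rho\|_{H^{-\sigma}}^2\big\rangle\leq C(\Hc_N^{\mathrm q}+C_*).
\]
If $U^2\leq L_N$, there are both symmetric and antisymmetric data with $\Hc_N^{\mathrm q}(0)\leq C$.
\end{theorem}
\begin{proof}
\noindent{\bf Conservation laws.} Let $J\coloneqq\hbar\operatorname{Im}(\bar\Psi\nabla\Psi)$. We claim that, for $\Phi\in C^1([0,T]\times\Lambda^N)$ and in time-integrated form,
\begin{align}
\frac d{dt}\langle\Phi\rangle&=\langle\p_t\Phi\rangle+\int\nabla\Phi\cdot J,\label{q1}\\
\frac d{dt}\int\bu\cdot J&=\int\p_t\bu\cdot J+\hbar^2\int\nabla\bu:\operatorname{Re}(\nabla\bar\Psi\otimes\nabla\Psi)-\Big\langle\frac{\hbar^2}4\Delta\dv\bu+\bu\cdot\nabla W\Big\rangle .\label{q2}
\end{align}
For $C^2$ potentials and $H^1$ data, these are the standard local conservation laws of mass and momentum.

To treat $W$, fix $N$ and add a constant so that $W\geq1$. By \eqref{cb} and \eqref{gb}, $|\bu\cdot\nabla W|\leq C_NW$. Let $\theta$ be smooth, concave and nondecreasing, with $\theta(z)=z$ for $z\leq1$ and $\theta$ constant for $z\geq2$. The potentials $W_n\coloneqq n\theta(W/n)$ are $C^2$ and increase to $W$. They satisfy $|\bu\cdot\nabla W_n|\leq C_NW_n$, because $z\theta'(z)\leq\theta(z)$.

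Let $\Psi_n$ be the corresponding solutions with datum $\Psi^0$. An increasing sequence of closed nonnegative forms with densely defined limit converges in the strong resolvent sense \cite{Sim78}. Hence $\Psi_n^t\to\Psi^t$ in $L^2$ for each $t$. The energies also converge, since they are conserved and converge at $t=0$. So $(\hbar\nabla\Psi_n^t/\sqrt2,\,W_n^{1/2}\Psi_n^t)$ converges weakly in $L^2$ to $(\hbar\nabla\Psi^t/\sqrt2,\,W^{1/2}\Psi^t)$ with convergence of norms, and therefore strongly. The functions $\bu\cdot\nabla W_n/W_n$ are bounded and converge almost everywhere. Dominated convergence in time now gives \eqref{q1} and \eqref{q2}.

\medskip\noindent{\bf Gronwall argument.} Let $j\coloneqq J-\bu|\Psi|^2=\operatorname{Re}(\bar\Psi\,\mathsf D\Psi)$. In components,
\[
\hbar^2\operatorname{Re}(\p_a\bar\Psi\,\p_b\Psi)=\operatorname{Re}(\overline{\mathsf D_a\Psi}\,\mathsf D_b\Psi)+\bu_aj_b+J_a\bu_b .
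\]
Expand $\|\mathsf D\Psi\|^2_{L^2}$, and use conservation of energy, \eqref{q2}, and \eqref{q1} with $\Phi=\frac12|\bu|^2$. We obtain
\begin{multline*}
\frac d{dt}\Big(\frac{U^2}{2N}\|\mathsf D\Psi\|_{L^2}^2+\langle E_N\rangle\Big)=\langle A_N[u]\rangle+\frac{\ep^2}4\Big\langle\int\Delta\dv u\,d\mu_N\Big\rangle\\
-\frac{U^2}N\int\Big((\p_t\bu+\bu\cdot\nabla\bu)\cdot j+\nabla\bu:\operatorname{Re}(\overline{\mathsf D\Psi}\otimes\mathsf D\Psi)\Big).
\end{multline*}
This is the average of \eqref{id1}, with $w_i$ replaced by the $i$-th block $j_i$ of $j$ and $w_i\otimes w_i$ by $\operatorname{Re}(\overline{\mathsf D_i\Psi}\otimes\mathsf D_i\Psi)$. There is one new term, of size $O(\ep^2)$, which is harmless because $\Hc_N^{\mathrm q}+C_*\geq1$. Likewise, \eqref{q1} with $\Phi=\int\phi\,d\mu_N$ is the average of \eqref{id2}. Since $|j_i|\leq|\Psi||\mathsf D_i\Psi|$, the proofs of Theorems~\ref{thm:main} and~\ref{thm:inc} apply once Propositions~\ref{prop:coer} and~\ref{prop:ren} are averaged against $|\Psi|^2$.

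\medskip\noindent{\bf Initial data.} In the proof of Proposition~\ref{prop:data}, fix a realization of the cubes $S_i$ for which $\frac1N\sum_Qn_Q^k+\|f_N\|_\g^2\leq C$. Then $F_N\leq C$ on $\prod_iS_i$. Let $z_i$ be the center of $S_i$. Let $\varphi_i$ be a fixed bump function, rescaled to be supported in $S_i$, normalized in $L^2$, and multiplied by $e^{iu^0(z_i)\cdot x/\hbar}$. Then
\[
U^2\|(-i\hbar\nabla-u^0)\varphi_i\|_{L^2}^2\leq C\big(m_{Q(i)}^2+U^2\ep^2\big)\leq Cn_{Q(i)}^{2}.
\]
As $k\geq3$, the product $\varphi_1\otimes\dots\otimes\varphi_N$ has $\Hc_N^{\mathrm q}(0)\leq C$. Its permutations have disjoint supports, so its normalized symmetrization and antisymmetrization have the same value of $\Hc_N^{\mathrm q}(0)$.
\end{proof}

\end{document}
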